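# Counting hyperelliptic curves and abelian surfaces by Faltings height, and elliptic curves by conductor, over $\mathbb F_q(t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed, sufficiently large $q$, and outside small characteristics, we prove three asymptotic formulas over $\mathbb F_q(t)$. We count hyperelliptic curves of every genus by Faltings height. We count all principally polarized abelian surfaces by Faltings height, with two lower order terms. We count elliptic curves by conductor, which proves the function field analogue of Watkins's $X^{5/6}$ conjecture. The main tool is a sharp bound for the dimension of every equisingular family of Weierstrass equations.

## 1. Introduction

Let $k=\mathbb F_q$ have characteristic $p$, and let $K=k(t)$. The *Faltings height* $h(A)$ of an abelian variety over $K$ is the degree of the Hodge bundle of its Néron model over $\mathbb P^1$. For a curve $X$, put $h(X)=h(\operatorname{Jac}X)$. A *hyperelliptic curve* is a smooth projective double cover of $\mathbb P^1_K$ of genus $g\ge2$. This includes every curve of genus 2. All objects are counted up to $K$-isomorphism.

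### Previous results

Han and Park [HP] set out to count stable hyperelliptic curves and principally polarized abelian surfaces over $K$, and to explain the lower order terms. They enumerate quasi-admissible odd-degree equations of discriminant height at most $\mathcal B$, with main term of order $\mathcal B^{(2g+3)/(4g+2)}$. For stable curves with a Weierstrass section, and for their Jacobians, they give only upper bounds, in terms of the height of such an equation. Later work on hyperelliptic curves, such as [BSW, JP], also orders curves by the height of an equation.

For the Faltings height, asymptotics are known for elliptic curves. See de Jong [dJ] and Bejleri–Park–Satriano [BPS] over $K$, and Hortsch [Ho] over $\mathbb Q$. I know of no such result, over any global field, for all hyperelliptic curves of a genus $g\geq 2$ or for all principally polarized abelian surfaces.

For the conductor, even the elliptic case has been open. Over $\mathbb Q$, Watkins [Wa] conjectured that there are $\sim cX^{5/6}$ elliptic curves of conductor at most $X$. Duke and Kowalski [DK] proved the upper bound $O(X^{1+\epsilon})$. Shankar, Shankar and Wang [SSW] obtained asymptotics for subfamilies with small $j$-invariant in which either the Szpiro ratio is bounded by a constant less than $7/4$, or discriminant/conductor is squarefree. See [Co, CK] for related recent work. I know of no asymptotic for the full family over any global field.

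The difficulty is the same for both orderings: a curve with small Faltings height or conductor may have a large equation.

### New results

**Theorem A.** *Let $g\ge2$ and $\alpha=4+6/g$. There is $q_0(g)$ such that, if $q\ge q_0(g)$ and $p>2g+1$, the number of hyperelliptic curves of genus $g$ over $K$ of Faltings height $h$ is*
$$(c_g(h)+o(1))\,q^{\alpha h}\qquad(h\to\infty).$$
*The constant $c_g(h)$, given in (7.3), is positive and depends on $h$ only modulo $g^2$.*

*The same holds, with other positive constants, for the curves that are everywhere semistable, that have a rational Weierstrass point, or both. The proportion of curves with a rational Weierstrass point stays bounded away from $0$ and $1$ as $h\to\infty$.*

With $\mathcal B=q^{(8+4/g)h}$, the order of growth is $\mathcal B^{(2g+3)/(4g+2)}$.

**Theorem B.** *Let $q\ge q_0(2)$ and $p>5$, and put $a=2q^2/((q-1)\zeta_K(10))$. The number of principally polarized abelian surfaces over $K$ of Faltings height $h$ is*
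$$\tfrac12a^2\,h\,q^{10h}+b(h)\,q^{10h}+(c_2(h)+o(1))\,q^{7h},$$
*where $b(h)$ depends on $h$ only modulo $2$.*

With $\mathcal B=q^{10h}$, the terms have orders $\mathcal B\log\mathcal B$, $\mathcal B$ and $\mathcal B^{7/10}$. The first two come from the divisor of products in $\mathcal A_2$. The third comes from its complement $\mathcal M_2$.

Call an elliptic curve *separable* if its $j$-invariant is not in $K^p$. Every non-isotrivial curve is an iterated Frobenius twist of a separable one. Frobenius twists preserve the conductor, so they must be excluded to get a finite count.

**Theorem C.** *There is an absolute constant $q_0$ such that, if $q\ge q_0$ and $p>3$, the number of separable elliptic curves over $K$ with conductor of degree $N$ is*
$$(\gamma(N)+o(1))\,q^{5N/6}.$$
*The constant $\gamma(N)$, given in (3.3), is positive and depends on $N$ only modulo $12$. The average Mordell–Weil rank of these curves is bounded as $N\to\infty$.*

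In all three theorems $q$ is fixed. As in [EVW], it must be large enough to absorb an exponential bound on the complexity of certain varieties. Small $q$ is not treated here.

### Method

We stratify equations by the multiplicities of the zeros of their discriminant. The strata have at most exponential degree, so the problem is to bound their dimensions.

For elliptic curves we use a deformation-theoretic form of the Wronskian proof of the Mason–Stothers and Szpiro inequalities. Over $\mathbb C$, these dimensions were found by Kloosterman [Kl]. In higher genus we make no attempt to show that deformations are unobstructed. Instead, Theorem 6.1 bounds the degree of the bundle generated by Kodaira–Spencer classes, whatever its rank, by averaging over its nonzero Plücker coordinates.

**Notation.** We write $\Gamma(d)=H^0(\mathbb P^1,\mathcal O(d))$. At a place $v$, we let $u$ be a uniformizer and put $Q=q^{\deg v}$. The letter $C$ denotes constants depending only on the genus, in particular not on $q$. Implied constants may also depend on $q$.

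## 2. Strata and derivations

Let $V=\bigoplus_i\Gamma(d_i)$ be one of the spaces of Weierstrass equations in §3 or §4. Its discriminant map $\Delta:V\to\Gamma(D)$ is a polynomial of bounded degree, and $d_i\le C(D+1)$.

Two equations with $\Delta\neq0$ lie in the same *stratum* if the zeros of their discriminants define the same partition of $D$, and the greatest common divisors of their coefficients have the same degree.

**Lemma 2.1.** *There is a collection of irreducible closed subvarieties $Y\subset V_{\bar k}$, of total degree at most $C^{D+1}$, such that every $f_0\in V(\bar k)$ with $\Delta(f_0)\ne0$ lies on some $Y$ whose generic point is in the stratum of $f_0$.*

*Proof.* There are at most $2^D(D+1)$ strata. Fix one. Suppose its partition has $n_i$ parts equal to $i$, and its gcd has degree $r$.

Let $Z\subset\Gamma(D)$ be the cone over the image of the map $\prod\mathbb P^{n_i}\to\mathbb P^D$ given by $(M_i)\mapsto\prod M_i^i$. As in Hilbert's formula for coincident root loci,
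$$\deg Z\le\frac{(\sum n_i)!}{\prod n_i!}\prod i^{n_i}\le 4^D.$$

Consider the tuples $(f,G,f^*,P)$ with $G\in\Gamma(r)$, $f=Gf^*$ and $\Delta(f)=P\in Z$. Apart from $P\in Z$, these are at most $C(D+1)$ equations of bounded degree. By Bézout's inequality [He], the components of this variety have total degree at most $C^{D+1}$.

Take the closures of their projections to $V$. This does not increase degrees. If a component contains a lift of a point of the stratum, then its generic point maps into the stratum, by semicontinuity. ∎

We combine this with the standard bound
$$|Y\cap V(k)|\le(\deg Y)\,q^{\dim Y},\tag{2.1}$$
which does not require $Y$ to be defined over $k$.

We compute dimensions with derivations. Let $f_0\in Y$ be as in Lemma 2.1, and let $f$ be the generic point of $Y$. Choose the coordinate $t$ over $\bar k$ so that $\Delta(f_0)$ does not vanish at $\infty$. Let $F$ be the field generated over $\bar k(Y)$ by the zeros $\tau$ of $\Delta(f)$, and let $\Omega$ be its separable closure. Since $\bar k$ is perfect,
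$$\mathcal D=\operatorname{Der}_{\bar k}(\Omega)\quad\text{has dimension }\dim Y\text{ over }\Omega.$$

A derivation $\partial\in\mathcal D$ is determined by $\partial f$ and the elements $\partial\tau$. We extend it to $\Omega(t)^{\rm sep}$ by $\partial t=0$. On tame Puiseux series in $u=t-\tau$ it acts by
$$\partial=\partial_0-(\partial\tau)\frac d{du},\tag{2.2}$$
where $\partial_0$ differentiates the coefficients. Neither $\partial_0$ nor $u\,d/du$ lowers valuations.

The following observation will be used twice.

**Lemma 2.2.** *Let $\kappa$ be a linear map on a finite-dimensional space $T$, and let $l_\tau$ be finitely many linear forms on $T$. Put $T_0=\ker\kappa\cap\bigcap_\tau\ker l_\tau$. There is a set $\Sigma$ of indices such that $l_\tau|_{\ker\kappa}\neq0$ for $\tau\in\Sigma$, and*
$$\kappa(T)=\kappa\Big(\bigcap_{\tau\in\Sigma}\ker l_\tau\Big),\qquad \dim T=\dim\kappa(T)+|\Sigma|+\dim T_0.$$

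*Proof.* Choose $\Sigma$ to index a basis of the span of the restrictions $l_\tau|_{\ker\kappa}$. ∎

## 3. Elliptic curves by conductor

Let $p>3$, $V=\Gamma(4H)\oplus\Gamma(6H)$ and $\Delta=4A^3+27B^2$. Elliptic curves of height $H$ are given by *minimal* pairs $(A,B)$: those with $\Delta\ne0$ and with no place where $v(A)\ge4$ and $v(B)\ge6$. The curve is separable exactly when $2AB'-3A'B\ne0$. Each separable curve arises from $(q-1)/2$ pairs.

Put $\delta_v=0$, $v(\Delta)-1$ or $v(\Delta)-2$ according as the reduction is good, multiplicative or additive. With $\delta=\sum\delta_v\deg v$, the conductor has degree $12H-\delta$.

**Proposition 3.1.** *Let $f_0\in Y$ be as in Lemma 2.1, with $f_0$ minimal and separable. Then $\dim Y\le10H-\delta(f_0)+2$.*

*Proof.* The generic pair $(A,B)$ is minimal and separable, since these are open conditions. Its bad points specialize bijectively to those of $f_0$, and additive points specialize to additive points. So its invariant $\delta$ is at least $\delta(f_0)$.

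For $(\dot A,\dot B)\in V(\Omega)$, put $\dot\Delta=12A^2\dot A+54B\dot B$. Let $T$ be the space of tuples $(\dot A,\dot B,(\dot\tau)_\tau)$, with $\dot\tau\in\Omega$, such that
$$v_\tau(\dot G+\dot\tau G')\ge v_\tau(G)\qquad(G=A,B,\Delta)$$
at every zero $\tau$ of $\Delta$. By (2.2), $\mathcal D$ embeds in $T$.

Define $\kappa=2A\dot B-3B\dot A\in\Gamma(10H)$. Then
$$27B\kappa=A\dot\Delta-3\dot A\Delta.$$
Let $a,b,m$ be the valuations of $A,B,\Delta$ at $\tau$. The two expressions for $\kappa$ give
$$v_\tau(\kappa)\ge\max(a+b,\ a-b+m)-1,\tag{3.1}$$
and the term $-1$ can be dropped if $\dot\tau=0$.

The right side of (3.1) is at least $\delta_\tau$. This is immediate if $(a,b)=(0,0)$ or $(2,3)$. Otherwise the reduction is additive, and either $m=3a<2b$ with $a\le3$, or $m=2b<3a$ with $b\le5$. In each of these cases $a+b\ge m-1$.

Apply Lemma 2.2 to the forms $\dot\tau$. An element of $T_0$ has $(\dot A,\dot B)=(4\mu A,6\mu B)$, where $12\mu=\dot\Delta/\Delta$ has no poles. So $\dim T_0\le1$.

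All elements of $\kappa(T)$ vanish on a fixed divisor of degree $\delta+|\Sigma|$. Also $\kappa(T)\ne0$, because $(A',B',(-1)_\tau)\in T$ and the curve is separable. Hence $\dim\kappa(T)\le10H-\delta-|\Sigma|+1$, and so $\dim T\le10H-\delta+2$. ∎

*Proof of Theorem C.* Let $M(H,j)$ be the number of minimal separable pairs in $V(k)$ with $\delta=j$. We claim that, for $q\ge q_0$,
$$M(H,j)\ll q^{10H-11j/12}\quad\text{for all }H,j.\tag{3.2}$$
If $H<2j$, then Lemma 2.1, (2.1) and Proposition 3.1 give $M(H,j)\ll C^jq^{10H-j}$. This suffices for large $q$.

For $H\ge2j$ we use the local densities from Tate's algorithm (see [SSW, Table 1]). The last row below is the Haar measure divided by $1-Q^{-1}$, and $m\geq1$.

| type | $I_0$ | $I_m$ | $II$ | $III$ | $IV$ | $I_0^*$ | $I_m^*$ | $IV^*$ | $III^*$ | $II^*$ |
|---|---|---|---|---|---|---|---|---|---|---|
| $\delta_v$ | 0 | $m-1$ | 0 | 1 | 2 | 4 | $m+4$ | 6 | 7 | 8 |
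| measure | 1 | $\frac{Q-1}{Q^{m+1}}$ | $Q^{-2}$ | $Q^{-3}$ | $Q^{-4}$ | $Q^{-5}$ | $\frac{Q-1}{Q^{m+6}}$ | $Q^{-7}$ | $Q^{-8}$ | $Q^{-9}$ |

Let $\mu_v(i)$ be the measure of the minimal pairs with $\delta_v=i$. For $i\ge1$ we have $\mu_v(i)\le3Q^{-i-1}$, and this set is defined modulo $u^{6i}$. When $H\geq 2j$, the space $V(k)$ is equidistributed modulo any divisor of degree $6j$. Summing over the possible divisors $\sum\delta_v v$ gives
$$M(H,j)\le q^{10H+2-11j/12}\prod_v\Big(1+3\sum_{i\ge1}Q^{-1-i/12}\Big).$$
The product converges, which proves (3.2).

Define positive numbers $m_j$ by
$$\sum_j m_jT^j=\prod_v\sum_{i\ge0}\mu_v(i)T^{i\deg v}.$$
We claim that $M(H,j)/q^{10H+2}\to m_j$ for fixed $j$. Take $R>j$. Consider the pairs that are minimal at all places of degree at most $R$, and for which these places contribute exactly $j$ to $\delta$. Their limiting density is the coefficient of $T^j$ in the truncated product. They include all pairs counted by $M(H,j)$. Each remaining pair is of one of three kinds.

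* It is not separable. These pairs have density zero, since $2AB'=3A'B$ imposes independent conditions of probability at most $2/Q$ at the finite places.
* It is nonminimal at a place of degree greater than $R$. These have upper density $O(q^{-3R})$, as one sees from $v(A)\geq4$.
* It is minimal and separable with $\delta>R$. These have upper density $O(q^{-11R/12})$, by (3.2).

Letting $R\to\infty$ proves the claim.

The required count is $\frac2{q-1}\sum_{12H-j=N}M(H,j)$. Here $10H=5N/6+5j/6$, so (3.2) permits dominated convergence. This gives the asymptotic, with
$$\gamma(N)=\frac{2q^2}{q-1}\sum_{j\equiv-N\ (\mathrm{mod}\ 12)}m_j\,q^{5j/6}.\tag{3.3}$$

For $q>32$, the average size of the 2-Selmer group is bounded when curves are ordered by height [HLN]. Hence $\sum_{h(E)=H}2^{\operatorname{rk}E}\ll q^{10H}$. Now use
$$\operatorname{rk}E\le j\log_2q+q^{-j}2^{\operatorname{rk}E}.$$
With (3.2), this shows that the curves counted by $M(H,j)$ have total rank $O((j+1)q^{10H-11j/12})$. Summing over $12H-j=N$ gives $O(q^{5N/6})$. ∎

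## 4. Hyperelliptic equations

From now on $g\ge2$, $n=2g+2$ and $p>n$. The last condition is equivalent to $p>2g+1$.

A *shape* consists of integers $d_i=d_0+ie$ for $0\le i\le n$, with $d_0$ even, $e\ge0$ and $d_1\ge0$. Its equations are
$$y^2=f=\sum a_ix^{n-i}z^i,\qquad f\in V=\bigoplus\Gamma(d_i),\qquad\Delta(f)\ne0.$$
They define double covers of the Hirzebruch surface $\mathbb F_e$. Every global Weierstrass model has this form, since $d_1<0$ would force $\Delta=0$. The Hodge bundle of the cover has degree
$$H=\frac g2d_{g+1}=\frac{g}{4(n-1)}\deg\Delta.\tag{4.1}$$

At a place $v$, write $f=u^cf_1$ with $f_1$ primitive. We use two local conditions.

* $f$ is *balanced* at $v$ if $c\le1$ and the curve $f_1=0$ has multiplicity at most $n/2$ at every geometric point of the fibre.
* $f$ is *mild* at $v$ if its reduction is nonzero and has no root of multiplicity at least 3.

An equation is *balanced* if it is balanced at every place.

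**Lemma 4.1.** *The number $\nu_v$ of balanced local models of a hyperelliptic curve is positive and finite. It is locally constant as a function of a balanced equation. If $f$ is mild at $v$, then it is balanced there and $\nu_v=1$.*

*Proof.* Models with $c\le1$ correspond to vertices of the Bruhat–Tits tree of $\mathrm{PGL}_2(K_v)$. Moving to a neighbour through a point of multiplicity $m$ replaces $f_1$ by $u^{-m}f_1(ux,z)$. This changes $v(\Delta(f_1))$ by $(n-1)(n-2m)$, and the reverse step has multiplicity $n-m$.

The multiplicities on one fibre sum to at most $n$. Hence $m$ is nonincreasing along a path, and $v(\Delta(f_1))$ is convex on the tree. A point of multiplicity greater than $n/2$ is unique, hence rational. So the balanced models are exactly the minima of this function.

A path of $r$ steps between minima gives $f_1$ a double root modulo $u^r$, so $r\le v(\Delta)$. All the assertions follow. ∎

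For balanced $f$ the branch curve is reduced, and we may take the canonical resolution of the double cover [BHPV, III.7 and V.22], which works equally in odd characteristic. One repeatedly blows up a singular point $P$ of the branch curve, of multiplicity $m_P$, and removes $2k_P$ copies of the exceptional curve from the pullback, where $k_P=\lfloor m_P/2\rfloor$.

A regular model $\mathcal X$ of the curve $X_f$ satisfies $h(X_f)=\chi(\mathcal O_{\mathcal X})+g-1$; see [LLR]. The standard formula for $\chi$ then gives
$$h(X_f)=H-\delta(f),\qquad\delta(f)=\sum_v\delta_v\deg v,\qquad\delta_v=\sum_P\binom{k_P}2.\tag{4.2}$$
The last sum runs over the centres above one geometric point over $v$. If $f$ is mild at $v$, then $\delta_v=0$.

**Lemma 4.2.** *Let $j\ge1$. Among equations with $\Delta\ne0$, the condition "$f$ is balanced at $v$ and $\delta_v\ge j$" depends only on $f$ modulo $u^{4nj}$.*

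*Proof.* Being balanced depends only on $f\bmod u^n$. For a balanced equation, all multiplicities in the resolution are at most $n/2+2\le n$.

Call a point *negligible* if it and all points in its first neighbourhood have multiplicity at most 3. This property passes to the points of the first neighbourhood. That is clear for a double point. For a triple point with exceptional curve $E$, a quadruple point in the second neighbourhood would force the strict transform to meet $E$ with multiplicity at least $2+2$. But the total intersection number is 3.

So negligible points and their successors contribute nothing to $\delta_v$. Any other point contributes at least 1 within two blowups. Thus $\delta_v\ge j$ is witnessed by at most $2j$ blowups.

Each blowup divides the equation by a divisor bounded by $n$ times the fibre. A congruence modulo $u^{4nj}$ therefore preserves all the multiplicities in such a sequence. ∎

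## 5. A local inequality

In this section the constant field is $\bar k$. At a place $v$, the roots of $f$ are defined over $\bar k((u^{1/n!}))$ and span a metric tree.

Choose a vertex of this tree at which each branch contains at most $n/2$ roots. In a coordinate adapted to that vertex, which we call *central*, the roots $\beta_i$ are integral and occupy at least three residue classes. Following [DDMM], a *cluster* is a proper subset $s$ of the roots, of size at least 2, cut out by a disc. Thus $2\le|s|\le g+1$. The clusters have lengths $\ell_s>0$ such that
$$v(\beta_i-\beta_j)=\sum_{s\ni i,j}\ell_s.$$
Put $L_v=\sum_s\ell_s$, and
$$\lambda(m)=\frac{m(n-m)}{8(n-1)}-\frac18\mathbf 1_{m\text{ odd}}.$$

We use three known facts. The Jacobian is tamely ramified because $p>n$.

**(F1)** If the curve is semistable at $v$, a cluster $s$ gives one node of thickness $2\ell_s$ if $|s|=2$, one node of thickness $\ell_s/2$ if $|s|$ is odd, and two nodes of thickness $\ell_s$ otherwise. These are all the nodes of the stable model, and their thicknesses are positive integers [Ka, DDMM].

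**(F2)** Let $b_v\ge0$ be the base change conductor of the Jacobian, that is, the local contribution to the Faltings height minus the stable Faltings height. It vanishes exactly when the reduction is semistable. The Cornalba–Harris formula ([CH], and [Ka, Ya] in positive characteristic) reads
$$h(X_f)=\sum_vh_v,\qquad h_v=b_v+\sum_s\lambda(|s|)\ell_s.$$

**(F3)** There are rational numbers $j_1,\dots,j_g\in[0,1)$ with sum $b_v$ such that a generator of tame inertia acts on $H^1$ with characteristic polynomial
$$\prod_r(T-e^{2\pi ij_r})(T-e^{-2\pi ij_r})\in\mathbb Z[T].$$
See [HN, §§3–4].

An *integral coordinate* for $f$ is a coordinate on the given local model in which $f_1$ has unit leading coefficient.

**Lemma 5.1.** *Let $f$ be balanced at $v$. In an integral coordinate, at most $n/2$ roots lie in any one class modulo $u$. Moreover $v(\Delta)\le C(1+L_v)$.*

*Proof.* Write $\theta_i$ for the roots. A class with more than $n/2$ roots is Galois stable, so its mean $x_0$ lies in $\bar k[[u]]$. Then $f_1=0$ has multiplicity greater than $n/2$ at $u=x-x_0=0$, a contradiction.

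Suppose $v(\theta_i-\theta_j)\ge1$, and choose two roots outside the class of $\theta_i$. A cross-ratio of these four roots has valuation at least $v(\theta_i-\theta_j)-2$. Computed in a central coordinate, this valuation is at most $2L_v$. Hence $v(\theta_i-\theta_j)\le2+2L_v$ for all $i\neq j$. Since $c\le1$, the bound on $v(\Delta)$ follows. ∎

If $v(\Delta)=1$, the roots in an integral coordinate are power series in $u^{1/2}$. There is exactly one cluster, of size 2 and length $1/2$. For larger $v(\Delta)$ we need the following inequality. Put
$$\sigma(m)=\alpha\lambda(m)-\frac{m(m-1)}{n-1}+\frac{(m-1)(m-2)}{n-4}.$$

**Lemma 5.2.** *We have $\sigma(m)\ge1/2$ for $2\le m\le g+1$. If $f$ is balanced at $v$ and $v(\Delta)\ge2$, then*
$$\alpha b_v+\sum_s\sigma(|s|)\ell_s\ge1.$$
*The inequality is strict if there are no clusters.*

*Proof.* With $r=m-1$, direct calculation gives
$$\sigma(m)-\frac\alpha8\mathbf 1_{m\text{ even}}=r\Big(\frac12-\frac{3r}{4g}+\frac{r-1}{2g-2}\Big)=\frac r4\Big(1+\frac{(g-3)(g-r)}{g(g-1)}\Big).$$
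This is at least $r/4$ for $2\le r\le g$. It also gives
$$\sigma(2)=1,\qquad\sigma(3)\ge1-\tfrac3g,\qquad\sigma(4)\ge2-\tfrac6g,\qquad\sigma(6)\ge3-\tfrac8g.$$
Therefore, for $3\le m\le g+1$,
$$\sigma(m)\ge\max(\tfrac12,1-\tfrac3g)\ \ (m\text{ odd}),\qquad\sigma(m)\ge\max(1,2-\tfrac6g)\ \ (m\text{ even}).\tag{5.1}$$

*Suppose $b_v=0$.* By (F1) and (5.1), the inequality holds unless there is no cluster, or just one, of size 2 and length $1/2$. In those cases the stable fibre is smooth, or irreducible with one node of thickness 1. The quotient of the stable model by the involution is then a $\mathbb P^1$-bundle. So the stable model is a mild Weierstrass model with $v(\Delta)\le1$. It is the only balanced model, contradicting $v(\Delta)\ge2$.

*Suppose $b_v>0$.* Some $j_r$ has denominator $M\ge2$, and by (F3) all primitive $M$-th roots of unity are eigenvalues. If $M\ne6$, there is an integer $a$ prime to $M$ with $1/4\le a/M\le1/2$. Indeed, take $a=1$ for $M=2$, and otherwise $(M-1)/2$, $M/2-1$ or $M/2-2$ according to $M\bmod4$. Hence either $b_v\ge1/4$, or exactly one $j_r$ is nonzero and it equals $1/6$.

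In the first case $\alpha b_v>1$. The same is true in the second case if $g=2$. It remains to treat $b_v=1/6$ with $g\ge3$.

The characteristic polynomial is now $(T^2-T+1)(T-1)^{2g-2}$. The 2-torsion of the Jacobian is obtained from the permutation module $\mathbb F_2^n$ on the roots by removing two trivial factors. Reducing modulo 2, we see that the generator of inertia has one cycle of length 3 on the roots, and all its other cycles have 2-power length. So some element of inertia acts as a 3-cycle.

We claim that some cluster has size at least 3. If not, then among the $n-3\ge5$ fixed roots there are three in distinct residue classes of a central coordinate. Inertia preserves the reductions of cross-ratios with these three roots. So the three moved roots lie in one residue class, a contradiction.

The curve becomes semistable over the extension of degree 6. By (F1), the cluster just found has length at least $1/3$ if its size is odd, and at least $1/6$ if its size is even. By (5.1) it contributes at least $1/3-1/g$. Since $\alpha/6=2/3+1/g$, the proof is complete. ∎

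## 6. The dimension theorem

**Theorem 6.1.** *There is $\eta=\eta(g)\in(0,1]$ with the following property. Let $Y\subset V_{\bar k}$ be an irreducible closed subvariety, and let $f_0\in Y(\bar k)$ be a balanced equation in the same stratum as the generic point of $Y$. Then*
$$\dim Y\le\alpha\,h(X_{f_0})-\eta\,\delta(f_0)+e+C.$$

The term $e$ accounts for the automorphisms of $\mathbb F_e$.

*Proof.* We use the notation $f,F,\Omega,\mathcal D$ of §2.

**Step 1: $f$ and $f_0$ have the same trees.** This is a form of Zariski's discriminant criterion for equisingularity.

Choose a discrete valuation ring of $F$ dominating $\mathcal O_{Y,f_0}$, and let $R$ be its completed strict henselization. The two equations are in the same stratum. So the zeros of $\Delta(f)$ reduce bijectively to those of $\Delta(f_0)$, and the gcd of the coefficients of $f$ reduces to that of $f_0$.

At a zero $\tau$, put $u=t-\tau$. After a change of $(x,z)$ over $\bar k$, we have $f=u^cf_1$, where $f_1$ has unit leading coefficient in $R[[u]]$. Its discriminant is a unit times a power of $u$. Since $p>n$, Abhyankar's lemma puts the roots in $R[[u^{1/n!}]]$. Each difference of roots divides a power of $u$, so it is a unit times a power of $u^{1/n!}$.

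The valuations of these differences are therefore the same for $f$ and $f_0$. We identify their clusters. The symbols $b_\tau$ and $h_\tau$ will refer to $f_0$.

**Step 2: the Kodaira–Spencer map and its kernel.** Choose a coordinate over $\bar k(t)$ in which all roots $\theta=(\theta_1,\dots,\theta_n)$ are finite. View $\mathcal A=\Omega(t)[x]/(f)$ inside $(\Omega(t)^{\rm sep})^n$ by evaluating at the roots. Let $\mathfrak s\subset\mathcal A$ be the $\Omega(t)$-span of $1,\theta,\theta^2$. Define
$$\kappa:\mathcal D\to\mathcal A/\mathfrak s,\qquad\partial\mapsto\partial\theta=-(\partial f)(\theta)/f_x(\theta).$$
Apply Lemma 2.2 to the forms $\partial\mapsto\partial\tau$.

We claim that $\dim T_0\le e+4$. For $\partial\in T_0$ we have $\partial\theta_i=\xi(\theta_i)$, where $\xi=(\xi_2x^2+\xi_1x+\xi_0)\,d/dx$ is a rational vertical vector field on $\mathbb F_e$. Away from the zeros of $\Delta$ it is regular, by Lagrange interpolation.

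At a zero $\tau$, use an integral coordinate. Since $\partial\tau=0$, (2.2) gives
$$v(\xi(\theta_i))\ge0,\qquad v(\xi_2(\theta_i+\theta_j)+\xi_1)\ge0\quad(i\neq j).$$
Subtracting gives $v(\xi_2(\theta_j-\theta_l))\ge0$ for all $j,l$. By Lemma 5.1 and Step 1, some difference of roots has valuation less than 1. As $v(\xi_2)$ is an integer, $\xi_2$ is integral. Then so are $\xi_1$ and $\xi_0$.

Thus $\xi$ is a global vertical vector field, and these form a space of dimension at most $e+3$. If $\xi=0$, then $\partial f=\mu f$, and $(2n-2)\mu=\partial\Delta/\Delta$ is constant. This proves the claim.

Putting $U=\kappa(\mathcal D)$, we obtain
$$\dim Y\le\dim U+|\Sigma|+e+4.\tag{6.1}$$
Moreover $U=\kappa(\mathcal D_\Sigma)$, where $\mathcal D_\Sigma$ consists of the derivations killing all $\tau\in\Sigma$.

No simple zero of $\Delta$ belongs to $\Sigma$. Indeed, elements of $\ker\kappa$ kill all cross-ratios of roots. At a simple zero some cross-ratio has valuation $1/2$, so (2.2) forces $\partial\tau=0$.

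**Step 3: the degree of the bundle generated by $U$.** Let $W\subset\mathcal A$ be the preimage of the $\Omega(t)$-span of $U$. Let $\rho\le n-3$ be its codimension.

Call $J\subset\{1,\dots,n\}$ a *basis* if projection to the coordinates in $J$ is an isomorphism on $W\otimes\Omega(t)^{\rm sep}$. The Galois group permutes the bases. Since $W\supset\mathfrak s$, any three indices lie in a common basis.

Choose a basis $J$ uniformly at random, and let $I$ be its complement. Write $\mathbf P$ and $\mathbf E$ for probability and expectation. There are symmetric, Galois-invariant rational weights $w_{ij}$, for $i\ne j$, with
$$\sum_{j\ne i}w_{ij}=\mathbf P(i\in I),\qquad w_{ij}\ge\frac{\mathbf P(i,j\in I)}{n-4}.\tag{6.2}$$
They are defined as follows.

* If $\rho=0$, take $w_{ij}=0$.
* If $\rho\ge2$, take $w_{ij}=\mathbf P(i,j\in I)/(\rho-1)$.
* If $\rho=1$, the element of $I$ is uniform on the support $S$ of the linear form defining $W$, and $|S|\ge4$. Take $w_{ij}=1/(|S|(|S|-1))$ for $i,j\in S$, and zero otherwise.

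Put $c_{ij}=1/(n-1)-w_{ij}$, so that $\sum_{j\neq i}c_{ij}=\mathbf P(i\in J)$.

Take $\partial_1,\dots,\partial_{n-\rho-3}\in\mathcal D_\Sigma$ whose images form a basis of $W/\mathfrak s$. Let $D_J$ be the minor on the rows $J$ of the matrix with columns
$$1,\ \theta,\ \theta^2,\ \partial_1\theta,\ \dots,\ \partial_{n-\rho-3}\theta.$$
For a place $v$ of $\Omega(t)$, extended in any way to the splitting field, put
$$\Lambda_v=-\mathbf E\,v(D_J)+\sum_{i\ne j}c_{ij}\,v(\theta_i-\theta_j),$$
where the sum is over ordered pairs. Galois invariance and the product formula give $\sum_v\Lambda_v\deg v=0$.

The number $\Lambda_v$ is unchanged by a fractional linear substitution $\beta=\phi(\theta)$, even when $\phi$ has Puiseux series coefficients. To see this, note that
$$\partial\beta_i=\phi'(\theta_i)\big(\partial\theta_i+P(\theta_i)\big)$$
for a polynomial $P$ of degree at most 2 independent of $i$. Also $(1,\beta_i,\beta_i^2)$ is $\phi'(\theta_i)(1,\theta_i,\theta_i^2)$ times a matrix of determinant 1 independent of $i$. So $D_J$ is multiplied by $\prod_{i\in J}\phi'(\theta_i)$. Meanwhile $(\theta_i-\theta_j)^2$ is multiplied by $\phi'(\theta_i)\phi'(\theta_j)$. The two changes cancel because $\sum_jc_{ij}=\mathbf P(i\in J)$.

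Let $\Lambda_v^*$ be the maximum of $\Lambda_v$ over all choices of the derivations. The space $U$ generates a vector bundle on $\mathbb P^1_\Omega$ with generic fibre $W/\mathfrak s$. For a fixed choice of derivations, the wedge of their images is a section of the determinant that vanishes to order $\Lambda_v^*-\Lambda_v$ at $v$. So the bundle has degree $\sum_v\Lambda_v^*\deg v$. It is globally generated, and hence
$$\dim U\le\sum_v\Lambda_v^*\deg v+n.\tag{6.3}$$
This includes the case $U=0$, where the list of derivations is empty.

**Step 4: local estimates.** If $v(\Delta)=0$, an integral coordinate shows that $\Lambda_v^*\le0$.

At a simple zero, the roots are power series in $u^{1/2}$. Expand $D_J$ using (2.2). The column $d\theta/du$ occurs at most once in each nonzero term, so $v(D_J)\ge-1/2$. Therefore
$$\Lambda_\tau^*\le\frac12+\frac1{n-1}=\frac{\alpha\lambda(2)}2\le\alpha h_\tau.\tag{6.4}$$

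At a multiple zero, use a central coordinate $\beta$. Call a column $\zeta$ *Lipschitz* if $v(\zeta_i)\ge0$ and $v(\zeta_i-\zeta_j)\ge v(\beta_i-\beta_j)$ for all $i,j$. A $J$-minor of Lipschitz columns has valuation at least
$$\sum_s\ell_s(|s\cap J|-1)^+.$$
This follows by ordering $J$ and subtracting from each row the row of the nearest earlier root.

The columns $1,\beta,\beta^2,\partial_0\beta$ and $u\,d\beta/du$ are Lipschitz. Expanding $D_J$ as before loses at most 1 from this bound. It loses nothing if $\tau\in\Sigma$, since then all $\partial_i\tau$ vanish. Writing $m=|s|$ and $z=|s\cap I|$, and using (6.2), we get
$$\Lambda_\tau^*+\mathbf 1_{\tau\in\Sigma}\le1+\sum_s\ell_s\Big(\frac{m(m-1)}{n-1}-\mathbf E\,G_m(z)\Big),$$
where
$$G_m(z)=(m-z-1)^++\frac{z(z-1)}{n-4}.$$

For $z\le m-2$ we have
$$G_m(z+1)-G_m(z)=-1+\frac z{g-1}\le0,$$
since $m\le g+1$. The inequality is strict when $z\le\max(m-3,0)$. Also $G_m(m)>G_m(m-1)$. So the minimum of $G_m$ is
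$$G_m(m-1)=\frac{(m-1)(m-2)}{n-4}.$$
Some basis contains $\min(m,3)$ elements of $s$, and for that basis the minimum is not attained. Hence
$$\epsilon_s:=\mathbf E\,G_m(z)-G_m(m-1)>0.$$

It follows that
$$\alpha h_\tau-\Lambda_\tau^*-\mathbf 1_{\tau\in\Sigma}\ \ge\ \alpha b_\tau-1+\sum_s\ell_s\big(\sigma(|s|)+\epsilon_s\big).\tag{6.5}$$
By Lemma 5.2, the right side is strictly positive and at least $L_\tau/2-1$.

Its denominator is bounded in terms of $g$. Indeed, $\ell_s\in\frac1{n!}\mathbb Z$, there are at most $2^n$ bases, and (F3) bounds the denominator of $b_\tau$. So the right side of (6.5) is at least $(1+L_\tau)/C$. By Lemma 5.1, it is at least $\eta\,v_\tau(\Delta)$ for some $\eta=\eta(g)\in(0,1]$.

**Step 5: conclusion.** Combining (6.1) and (6.3)–(6.5) with (F2) gives
$$\dim Y\le\alpha h(X_{f_0})-\eta\sum_{v_\tau(\Delta)\ge2}v_\tau(\Delta)+e+n+4.$$
By (4.1), (4.2) and (F2),
$$\delta(f_0)=\sum_\tau\Big(\frac{g\,v_\tau(\Delta)}{4(n-1)}-h_\tau\Big).$$
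A simple zero contributes at most 0, since $\lambda(2)/2=g/(4(n-1))$. Any other zero contributes at most $v_\tau(\Delta)$. The theorem follows. ∎

Together with Lemma 2.1, (2.1) and (4.2), this gives the following.

**Corollary 6.2.** *For every shape and every $j$, the balanced equations in $V(\bar k)$ with $\delta\ge j$ lie in a closed set $Z_j$ such that*
$$|Z_j\cap V(k)|\ll C^Hq^{\alpha H+e-(\alpha+\eta)j}.$$

## 7. Proof of Theorem A

Put $r=\min(e,d_1)$. There are two types of shape.

* **Type I:** $d_0\ge0$. Then $r=e$ and $\dim V=\alpha H+n+1$. For fixed $r$, the height $H$ runs through a progression $H\equiv g(g+1)r/2\pmod g$. We call all coefficients *long*.
* **Type II:** $d_0<0$, so $a_0=0$ and we need $a_1\ne0$. Then $r=d_1$ and $\dim V=\alpha H+e-r+n$. For fixed $r$, the height runs through a progression $H\equiv g(g+1)r/2\pmod{g^2}$. We call $a_2,\dots,a_n$ *long*.

A shape is determined by its type, $r$ and $H$. Every long coefficient has degree $d_i\geq 2H/g^2-(g+1)r$.

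### A uniform bound

**Proposition 7.1.** *Let $q\ge q_0(g)$, and let $M(V,j)$ be the number of balanced $f\in V(k)$ with $\delta(f)=j$. Then*
$$q^{-e}M(V,j)\ll q^{\alpha(H-j)}\cdot\begin{cases}q^{-\eta j/2}&\text{if }r<(2\alpha+2)j,\\ q^{-j-r/2}&\text{otherwise.}\end{cases}\tag{7.1}$$

*Proof.* The second case follows from $|V(k)|\asymp q^{\alpha H+e-r}$. In the first case it suffices to prove
$$M(V,j)/|V(k)|\ll C^jq^{r-(\alpha+\eta)j},\tag{7.2}$$
and then to take $q^{\eta/2}\ge C$. So we must replace $C^H$ in Corollary 6.2 by $C^j$. We do this by passing to a smaller shape.

Let $V'$ be the smallest shape, of the same type and with the same $r$, whose long coefficients have degree at least $4nj$. Its height satisfies $H'\le Cj$. If $H\le H'$, then Corollary 6.2 already gives (7.2). So assume $H>H'$.

Fix a local generator of $\mathcal O(1)$ at each place. Let $E$ be an effective divisor of degree $j$ on $\mathbb P^1_k$. A *class* is a choice of the long coefficients modulo $4nE$, together with $a_1$ in type II. Call it *$E$-good* if it contains a balanced $f\in V(k)$ with $\sum\delta_v v=E$. The $E$-good classes occupy the same proportion $\mu(E)$ of $V(k)$ and of $V'(k)$. The left side of (7.2) is at most $\sum_E\mu(E)$.

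An $E$-good class defines an affine subspace of $V'$. Its general $\bar k$-point has $\Delta\neq0$ and is mild away from $E$. Indeed, the long coefficients can take arbitrary values at any point outside $E$, and failure to be mild has codimension 2 in each fibre. The only exceptions are the finitely many zeros of $a_1$ in type II, where the codimension is 1.

By Lemma 4.2, this general point is balanced with $\delta\ge j$. Hence the whole affine subspace lies in the closed set $Z'_j\subset V'$ of Corollary 6.2.

An element of $V'(k)$ with $\Delta\ne0$ lies in an $E$-good class for at most $2^{\deg\Delta+j}\le C^j$ divisors $E$, because $E$ must be supported on the zeros of $\Delta$. The elements with $\Delta=0$, and with $a_1\neq0$ in type II, have proportion $O(q^{-4nj})$ by the Schwartz–Zippel lemma. Each of them occurs for $O(q^j)$ divisors. Therefore
$$\sum_E\mu(E)\ll C^j\frac{|Z'_j\cap V'(k)|}{|V'(k)|}+q^{j-4nj}\ll C^jq^{r-(\alpha+\eta)j}.\qquad∎$$

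### The main term

Let $G_e$ be the group of changes of the variables $x,z,y$ that preserve a given shape, acting faithfully on the ambient line bundle. Its order is $(q-1)(q^3-q)$ for $e=0$, and $(q-1)^2q^{e+1}$ for $e>0$.

A curve has $\nu=\prod_v\nu_v$ balanced global models. By the orbit–stabilizer formula and (4.2), the number of curves of Faltings height $h$ is
$$\sum_{j\ge0}\ \sum_{V:\,H=h+j}\ \frac1{|G_e|}\sum_{\substack{f\in V(k)\text{ balanced}\\ \delta(f)=j}}\frac{|\operatorname{Aut}X_f|}{\nu(f)}.$$
We have $|\operatorname{Aut}X_f|\le2\cdot n!$, and the last factor in (7.1) is summable over $(r,j)$. So, after dividing by $q^{\alpha h}$, we may take the limit term by term as $h\to\infty$ in a class modulo $g^2$.

Fix the type, $r$ and $j$, and also $a_1\ne0$ in type II. As $H\to\infty$, the long coefficients equidistribute at any finite set of places. We have $|\operatorname{Aut}X_f|=2$ outside a proper Zariski closed subset of the space of long coefficients over $K$. Such a subset has density zero.

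Failure to be mild is a condition of codimension 2 on that space. By the Ekedahl–Poonen sieve [Po, Lemma 5.1], the upper density of equations meeting a codimension 2 condition at some place of degree greater than $R$ tends to 0 as $R\to\infty$.

At mild places, $f$ is balanced, $\nu_v=1$ and $\delta_v=0$. At every place these data are locally constant outside the null set $\Delta=0$, by Lemmas 4.1 and 4.2. Hence the mean of $\mathbf 1_{\text{balanced},\,\delta=j}/\nu$ tends to the coefficient of $T^j$ in
$$\prod_v\int_{\text{balanced}}\nu_v(f)^{-1}\,T^{\delta_v(f)\deg v}\,df.$$
Here the long coefficients range over $\mathcal O_v$ with Haar probability measure.

Call this coefficient $\varphi_j$ in type I and $\varphi_j(a_1)$ in type II. We obtain the asymptotic of Theorem A, with
$$c_g(h)=2\sum_{j\ge0}q^{\alpha j}\Bigg(\sum_r\frac{q^{n+1}}{|G_r|}\varphi_j+\sum_r\frac{q^{n-2r-2}}{(q-1)^2}\sum_{0\ne a_1\in\Gamma(r)}\varphi_j(a_1)\Bigg).\tag{7.3}$$
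The two sums over $r\ge0$ are restricted by $h+j\equiv g(g+1)r/2$, modulo $g$ and modulo $g^2$ respectively.

Both types contribute positively for every $h$. To see this, take $r=0$ and $j\ge1$ in the required class. At one place of degree $j$, require $f$ to be close to $(x^3-u^6z^3)f_2$, where $f_2$ has separable reduction prime to $x$. Such an equation is balanced and semistable there, with $\delta_v=1$. At all other places, require $f$ to be mild. These conditions have positive density.

Semistability is locally constant by the criterion of [DDMM], and it holds at mild places. So it can be inserted in the local integrals, and the example above shows that the constants stay positive.

Every curve of type II has a rational Weierstrass point, at $z=0$. In type I, the equations with a rational root have density zero. This is because, independently at each place, a proportion bounded away from zero of the reductions have no rational root. So the curves with a rational Weierstrass point contribute exactly the type II part of (7.3). This completes the proof of Theorem A. ∎

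## 8. Proof of Theorem B

By Weil's classification (see [GGR, Theorem 3.1]), a principally polarized abelian surface over $K$ is exactly one of the following:

* the Jacobian of a smooth curve of genus 2, unique up to isomorphism;
* the product of an unordered pair of elliptic curves;
* the Weil restriction of an elliptic curve over a quadratic extension $K'/K$, unique up to conjugation.

By Theorem A, the Jacobians contribute $(c_2(h)+o(1))q^{7h}$. We count the other two kinds with error $O(hq^{6h})$. For this we need the usual count of elliptic curves, with an error term that is uniform in the field.

**Lemma 8.1.** *Let $K'$ be $K$ or a quadratic extension with constant field $k$. Let $\gamma$ be its genus and $\mathsf J$ its class number. Uniformly in $K'$, the number of elliptic curves over $K'$ whose Hodge bundle has degree $d\ge0$ is*
$$\mathsf J\Big(\frac{2q^{10d+2-2\gamma}}{(q-1)\zeta_{K'}(10)}+O(q^{6d})\Big).$$
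*If $K'\neq K$, then $O(\mathsf Jq^{6d})$ of them are isomorphic to their conjugates.*

*Proof.* For each line bundle $L$ of degree $d$, the number of pairs $(A,B)\in H^0(L^4)\oplus H^0(L^6)$ is $q^{10d+2-2\gamma}+O(q^{6d})$. If $4d>2\gamma-2$, this is Riemann–Roch. Otherwise $\gamma\ge2d+1$, and Clifford's theorem and Riemann–Roch give $h^0(L^4)\le2d+1$ and $h^0(L^6)\le4d+1$. Then both the count and the main term are $O(q^{6d})$.

The pairs with $AB\Delta=0$ number $O(q^{6d})$.

Every triple $(L,A,B)$ with $\Delta\ne0$ comes from a unique minimal triple and a unique effective divisor. There are $O((2q)^i)$ effective divisors of degree $i$, uniformly in $K'$. So Möbius inversion divides the main term by $\zeta_{K'}(10)$ and preserves the error term. Each curve with $AB\ne0$ arises from $(q-1)/2$ minimal pairs. This proves the formula.

If a curve is isomorphic to its conjugate, then $A$ and $B$ are invariant under one of at most $q-1$ isomorphisms between $L$ and its conjugate. The ratio of two nonzero invariant sections lies in $K$. So the invariant sections of $L^i$ form a space of dimension at most $id/2+1$. This gives the last assertion. ∎

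**Products.** By Lemma 8.1, there are $N_i=aq^{10i}+r_i$ elliptic curves of height $i$ over $K$, with $r_i=O(q^{6i})$. The height is additive, so the number of products of height $h$ is
$$\frac12\sum_{i=0}^hN_iN_{h-i}+O(q^{5h})=\Big(\frac{a^2}2(h+1)+a\sum_{i\ge0}r_iq^{-10i}\Big)q^{10h}+O(hq^{6h}).$$

**The constant quadratic extension.** A curve of height $d$ over $\mathbb F_{q^2}(t)$ has Weil restriction of height $2d$. Apply Lemma 8.1 with $q^2$ in place of $q$. The curves isomorphic to their conjugates number $O(q^{10d})$, since their pairs $(A,B)$ are fixed by one of boundedly many semilinear maps. The contribution is therefore
$$\mathbf 1_{h\text{ even}}\,\frac{q^{10h+4}}{(q^2-1)\,\zeta_{\mathbb F_{q^2}(t)}(10)}+O(q^{6h}).$$

**The other quadratic extensions.** Néron models commute with Weil restriction. So the Lie algebra of the Néron model of the restriction is the pushforward of $L^{-1}$ to $\mathbb P^1$. Riemann–Roch then gives $h=d+\gamma+1$.

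There are $O(q^{2\gamma})$ extensions of genus $\gamma$, and $\mathsf J\le(\sqrt q+1)^{2\gamma}\le q^{2\gamma}$. The errors from Lemma 8.1 therefore sum to
$$O\Big(\sum_\gamma q^{4\gamma+6(h-\gamma)}\Big)=O(q^{6h}).$$
The contribution of these extensions is
$$q^{10h}\sum_{K'}\frac{\mathsf J\,q^{-12\gamma-8}}{(q-1)\zeta_{K'}(10)}+O(q^{6h}).$$
The series converges, and including the fields with $\gamma\ge h$ changes the total by only $O(q^{2h})$.

Adding these three contributions to that of the Jacobians proves Theorem B. ∎
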